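\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the regularity of transfer functions for cocycles with values in the group $SU(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fr\c{a}czek proved that a $C^1$--cocycle over an irrational rotation, with values in $SU(2)$ and with nonzero degree, is measurably cohomologous to a diagonal cocycle. We show that if the cocycle is in the H\"older--Zygmund class $\cC^s$, $s>1$, then the transfer function can be chosen in $\cC^{s-1}$. No arithmetic condition is needed, and the result extends to all compact connected Lie groups. It is sharp over every irrational rotation: the loss of one derivative cannot be reduced, and there are $C^1$--cocycles with nonzero degree whose skew products are minimal.
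\end{abstract}

\section{Introduction}

Let $Tx=x+\alpha$ be an irrational rotation of $\T=\R/\Z$, and let $\lambda$ be Lebesgue measure. Let $G$ be a compact connected Lie group, realized as a subgroup of $U(m)$. A function $\varphi:\T\to G$, called a {\em cocycle}, defines the skew product
\[T_\varphi(x,g)=(Tx,g\,\varphi(x))\]
on $\T\times G$ and the iterates $\varphi^{(n)}(x)=\varphi(x)\varphi(Tx)\cdots\varphi(T^{n-1}x)$. Cocycles $\varphi$ and $\delta$ are {\em cohomologous}, with {\em transfer function} $p:\T\to G$, if $\delta=p\,\varphi\,(p\circ T)^{-1}$.

In \cite{Fr1} K.~Fr\c{a}czek defined the degree of a $C^1$--cocycle with values in $SU(2)$. His main theorem says that a cocycle with nonzero degree is cohomologous to a diagonal one. The transfer function he obtains is only measurable. Its regularity, or that of the associated invariant section, enters as an extra hypothesis in his spectral results and in those of R.~Tiedra de Aldecoa \cite{Ti}.

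Regular transfer functions have since been found under arithmetic conditions. For recurrent Diophantine $\alpha$, R.~Krikorian \cite{Kr} and Fr\c{a}czek \cite{Fr2} showed, by renormalization and a KAM scheme, that a $C^\infty$--cocycle with nonzero degree is $C^\infty$--cohomologous to
\begin{equation}\label{normal}
x\mapsto\diag(e^{2\pi i(rx+w)},e^{-2\pi i(rx+w)}),\qquad r\in\Z,\ w\in\R .
\end{equation}
N.~Karaliolios \cite{Ka} extended this, under the same condition, to cocycles with regular degree in compact semisimple groups. X.~Hou, Y.~Pan and Q.~Zhou \cite{HPZ} proved the analytic version for $SO(3)$, again for recurrent Diophantine $\alpha$, and raised the problem of treating all irrational $\alpha$.

Our purpose is to determine how regular the transfer function is, for every irrational $\alpha$ and in finite smoothness. We find that exactly one derivative is lost as soon as $\varphi$ is of class $\cC^s$ with $s>1$, and that for $C^1$--cocycles there may be no continuous transfer function at all.

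\section{Degree of cocycle and main results}

For $m\times m$ matrices put $\langle X,Y\rangle=\frac1m\operatorname{Re}\operatorname{tr}X^*Y$ and $|X|=\sqrt{\langle X,X\rangle}$. Let $\varphi:\T\to G$ be of class $C^1$, and let $\omega$ be the modulus of continuity of $D\varphi$. Set
\[a=-i\,D\varphi\,\varphi^{-1},\qquad Uf=\varphi\,(f\circ T)\,\varphi^{-1}.\]
Then $a$ is Hermitian, $|Uf|=|f|\circ T$, and
\[a_n:=-i\,D\varphi^{(n)}(\varphi^{(n)})^{-1}=\sum_{j=0}^{n-1}U^ja .\]
By the ergodic theorem (see \cite[Lemma 2.3]{Fr1}), the functions $b_n=a_n/n$ converge in $L^2$ and almost everywhere to a bounded Hermitian function $\psi$ with $U\psi=\psi$. Our $\psi$ differs from that of \cite{Fr1} by the factor $i$. By ergodicity, almost all values of $\psi$ lie in one conjugacy class $\cO_G$ under $G$. We write $\cO\supset\cO_G$ for the conjugacy class under $U(m)$. The constant $d(\varphi)=|\psi|$ is the {\em degree} of $\varphi$.

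For $s>0$ we denote by $\cC^s$ the H\"older--Zygmund class. It equals $C^s$ if $s$ is not an integer and contains $C^s$ if $s$ is an integer. We use its standard descriptions by Littlewood--Paley blocks and by finite differences \cite{Tr}, and its stability under products and under composition with smooth maps.

\begin{theo}\label{main}
Let $\alpha$ be irrational and let $\varphi:\T\to G$ be of class $\cC^s$, $s>1$. Fix $\psi_0\in\cO_G$ and let $Z$ be its centralizer in $G$. Then:
\begin{enumerate}
\item[(i)] $\psi\in\cC^{s-1}$ and $b_n\to\psi$ uniformly;
\item[(ii)] there is $p:\T\to G$ of class $\cC^{s-1}$ such that $p\psi p^{-1}=\psi_0$ and the cocycle $\delta=p\,\varphi\,(p\circ T)^{-1}$ takes values in $Z$;
\item[(iii)] if $s>2$, then $p$ can be chosen so that $\delta\in\cC^s$.
\end{enumerate}
If $\varphi$ is $C^\infty$ or real analytic, then so are $\psi$, $p$ and $\delta$. If $\varphi$ is only of class $C^1$ and
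\begin{equation}\label{logdini}
\int_0^1\omega(t)\log\frac1t\,\frac{dt}t<\infty,
\end{equation}
then (i) and (ii) hold with $\psi$ and $p$ continuous.
\end{theo}

Put $\sigma=\diag(1,-1)$.

\begin{cor}\label{su2}
Let $G=SU(2)$ and $d(\varphi)\ne0$. Under any of the hypotheses of Theorem~\ref{main}, $\varphi$ is cohomologous to a diagonal cocycle $\diag(\gamma,\bar\gamma)$ with the regularity stated there, and $d(\varphi)=2\pi\deg\gamma$. Every continuous transfer function $p$ from $\varphi$ to a diagonal cocycle satisfies $p^{-1}\sigma p=\pm\psi/d(\varphi)$.
\end{cor}

In particular, for $s>2$ the hypothesis on the transfer function in \cite[Corollary~6.5]{Fr1} always holds. The next theorem shows that neither the condition $s>1$ nor the exponent $s-1$ can be improved, for any $\alpha$.

\begin{theo}\label{sharp}
Let $\alpha$ be irrational and let $r\ge1$ be an integer.
\begin{enumerate}
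\item[(i)] There is a $C^1$--cocycle $\varphi:\T\to SU(2)$ of degree $2\pi r$ such that $T_\varphi$ is minimal. It is not cohomologous to a diagonal cocycle by any continuous transfer function.
\item[(ii)] For every $s>1$ there is a $C^s$--cocycle $\varphi:\T\to SU(2)$ of degree $2\pi r$ such that no transfer function from $\varphi$ to a diagonal cocycle lies in $\cC^{s'}$ with $s'>s-1$.
\end{enumerate}
\end{theo}

We do not determine the exact modulus of continuity, between $C^1$ and \eqref{logdini}, at which the continuity of $\psi$ is lost.

The proof of Theorem~\ref{main} has two parts. In Sections~\ref{sden} and~\ref{sunif} we show that $\dist(b_n,\cO)\to0$ uniformly. The main difficulty is the range $q_n\ll N\ll q_{n+1}$ of times between consecutive denominators of $\alpha$, which we cross by means of a monotonicity formula. In Section~\ref{sreg} we use this uniformity to extend $\psi$ to complex $x$ and read off its regularity.

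In Sections~\ref{sden}--\ref{sreg}, $C$ denotes constants independent of the scales under discussion. We record two elementary estimates. Since $|a_j|\le Cj$, the formula for $a_n$ gives
\begin{equation}\label{equi}
|b_n(x)-b_n(y)|\le C\omega(|x-y|)+Cn|x-y| .
\end{equation}
Since $\sum_{l<j}U^lb_N=\frac1N\sum_{l<N}U^la_j$, we have, for all $j$ and $N$,
\begin{equation}\label{block}
\Big|a_j-\sum_{l<j}U^lb_N\Big|\le CN,\qquad |a_j-j\psi|\le CN+\sum_{l<j}|b_N-\psi|\circ T^l .
\end{equation}

\section{Iterates along the denominators}\label{sden}

Let $q_n$ be the denominators of the continued fraction of $\alpha$, and let $\beta_n$ be the difference between $q_n\alpha$ and the nearest integer. We need three classical facts: $|\beta_n|<1/q_{n+1}$; $q_{n+2}\ge2q_n$; and any $q_n$ consecutive points of an orbit of $T$ are more than $1/(2q_n)$ apart.

The following lemma is a form of the convergence of renormalization found in \cite{Kr,Fr2,Ka}. We give a direct proof.

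\begin{lem}\label{den}
Let $\varphi$ be of class $C^1$. As $n\to\infty$, uniformly over intervals $I$ of length $2/q_n$,
\[q_n\int_I|b_{q_n}-\psi|\to0\qquad\text{and}\qquad\sup_{x,y\in I}|b_{q_n}(x)-b_{q_n}(y)|\to0 .\]
\end{lem}

\pf Fix $\ep>0$ and choose $N$ such that $e=|b_N-\psi|$ has integral at most $\ep$. Put $q=q_n$ and $S=\sum_{l<q}e\circ T^l$. The intervals $T^lI$, $0\le l<q$, cover each point at most five times, so $\int_IS\le5\ep$. By \eqref{block},
\[q\int_I|b_q-\psi|\le5\ep+CN/q,\]
which proves the first claim.

Next, $b_q=\frac1q\sum_{j<q}U^jb_N+O(N/q)$. Let $x,y\in I$ and $j<q$. The function $F_j(u)=\varphi^{(j)}(u)\,b_N(T^jy)\,\varphi^{(j)}(u)^{-1}$ satisfies $DF_j=i[a_j,F_j]$. On $I$ it equals $U^jb_N+o(1)$, because $b_N$ is uniformly continuous. As $|a_j|\,|I|\le C$, we obtain
\[|U^jb_N(x)-U^jb_N(y)|\le\int_I\big|[a_j,U^jb_N]\big|+o(1),\]
uniformly in $j,x,y,I$. By \eqref{block},
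\[\big|[a_j,U^jb_N]\big|\le\big|[a_j-j\psi,U^jb_N]\big|+j\big|[\psi,U^jb_N-\psi]\big|\le C(N+S+q\,e\circ T^j).\]
Averaging over $j$ and integrating over $I$ gives $|b_q(x)-b_q(y)|\le C\ep+o(1)$. \qed

\section{Uniformity of the degree}\label{sunif}

The next lemma will be applied to a rescaling of $\varphi^{(q_n)}$. It says that an invariant section which is nearly constant in the mean at scale $1$ remains so at all scales down to $\sqrt{|\beta|}$, however small the shift $\beta$ is. The proof uses an identity of virial type.

\begin{lem}\label{key}
Fix $\cO$ and $L>0$. For every $\ep'>0$ there is $\ep>0$ with the following property. Let $0<|\beta|<1$. Let $\Phi:\R\to U(m)$ be of class $C^1$ and suppose that $A=-iD\Phi\,\Phi^{-1}$ satisfies $|A|\le L$. Let $f:\R\to\cO$ be measurable with
\begin{equation}\label{inv}
f(x)=\Phi(x)f(x+\beta)\Phi(x)^{-1}\quad\text{a.e.}
\end{equation}
Let $X\in\cO$ and put
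\[\vartheta(t)=\sup_{|x|\le t}|A(x)-A(0)|,\qquad M(t)=\frac1t\int_{-t}^t|f-X|^2 .\]
If $|A(0)-X|$, $\int_0^1\vartheta(t)\,dt/t$ and $M(1)$ are at most $\ep$, then $M(t)\le\ep'$ for all $t\in[\sqrt{|\beta|},1]$.
\end{lem}

\pf All constants depend only on $\cO$ and $L$. List the numbers $1$, $\sqrt{|\beta|}$ and those distances between eigenvalues of $\Phi(0)$ which lie between them. They cut $[\sqrt{|\beta|},1]$ into at most $m^2$ intervals. Let $[\tau,\Delta]$ be one of these. We prove that, for all sufficiently small $\eta$,
\begin{equation}\label{claim}
\ep\le\eta\ \text{ and }\ M(\Delta)\le\eta^3\quad\Longrightarrow\quad M\le C\eta\ \text{ on }[\tau,\Delta].
\end{equation}
At most $m^2$ applications of \eqref{claim} give the lemma.

For $t\le\Delta$ we have $M(t)\le\eta^3\Delta/t$. This settles the case $\tau\ge\eta^2\Delta$. So we put $R=\eta\Delta$ and assume $\tau<\eta R$. Note that
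\begin{equation}\label{top}
|\beta|\le\tau^2,\qquad M\le2\eta^2\ \text{ on }[R/2,\Delta].
\end{equation}

{\em Step 1: a function commuting with $\Phi$.} Any two eigenvalues of $\Phi(0)$ are at distance at most $\tau$ or at least $\Delta$. They therefore form clusters of diameter at most $\tau$, at mutual distance at least $\Delta$. Let $P_j$ be the spectral projections of the clusters. Pick an eigenvalue $\zeta_j$ in each cluster and put $\Phi_*=\sum\zeta_jP_j$. Then $|\Phi(0)-\Phi_*|\le\tau$.

Define $h(\zeta)=-i\log(\zeta/\zeta_j)$ on the disc $|\zeta-\zeta_j|<\Delta/3$. For matrices $Y$ within $\Delta/8$ of $\Phi_*$ in operator norm, $h(Y)$ is given by the Cauchy integral over the circles $|\zeta-\zeta_j|=\Delta/4$. On these circles $|h|\le C\Delta$ and the resolvent of $Y$ is bounded by $C/\Delta$. Hence the first derivative of $Y\mapsto h(Y)$ is bounded by $C$, and the second by $C/\Delta$. Moreover
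\[h(\Phi_*)=0,\qquad h'(\Phi_*)[Y]=\sum_j-i\zeta_j^{-1}P_jYP_j .\]
For $|x|\le4R$ put $H(x)=h(\Phi(x))$, and let $B=DH(0)$. The matrix $H(x)$ is Hermitian and commutes with $\Phi(x)$. The bounds above give $|DH|\le C$ and
\begin{equation}\label{H}
|H(0)|\le C\tau,\qquad|DH(x)-B|\le\theta(|x|),\quad\text{where }\theta(t)=C(\vartheta(t)+t/\Delta).
\end{equation}
They also give $B=\sum_jP_jA(0)P_j+O(\tau/\Delta)$.

Let $\bar f$ be the mean of $f$ over $[-R,R]$. By \eqref{top}, $|\bar f-X|\le\eta$. Averaging \eqref{inv} over $[-R,R]$ gives
\[\big|[\bar f,\Phi_*]\big|\le C(R+\tau+|\beta|/R)\le CR .\]
So $|P_j\bar fP_k|\le CR/\Delta=C\eta$ for $j\ne k$. As $|A(0)-X|\le\eta$, we conclude that $|B-X|\le C\eta$.

Let $X_1$ be a point of $\cO$ nearest to $B$, so that $|X_1-X|\le C\eta$, and put $W=X_1-f$. Since $|f|=|X_1|$, we have $\langle W,X_1\rangle=\frac12|W|^2$. The vector $B-X_1$ is normal to the compact manifold $\cO$ at $X_1$, so $|\langle W,B-X_1\rangle|\le C\eta|W|^2$. Therefore
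\begin{equation}\label{pos}
\tfrac14|W|^2\le\langle W,B\rangle\le|W|^2 .
\end{equation}

{\em Step 2: the identity.} Because $H(x)$ commutes with $\Phi(x)$, \eqref{inv} gives $\langle W(x),H(x)\rangle=\langle W(x+\beta),H(x)\rangle$. Let $\chi$ be a smooth function supported in $[-R,R]$. Multiplying by $\chi(x+\beta)$ and integrating, we obtain
\begin{equation}\label{virial}
\int\langle W,K\rangle\,dx=0,\qquad K(x)=\frac{\chi(x+\beta)H(x)-\chi(x)H(x-\beta)}{\beta}.
\end{equation}
Fix a smooth odd function $\kappa$ such that $0\le D\kappa\le1$, $D\kappa=1$ on $[-\frac12,\frac12]$ and $D\kappa=0$ outside $[-1,1]$. For $\tau\le\rho\le R$ take
\[\chi(x)=\frac{\kappa(x/\rho)-\kappa(x/R)}x .\]
With $v=\max(|x|,\rho)$ we have $|D^j\chi(x)|\le Cv^{-j-1}$ for $j=0,1,2$. Using $|\beta|\le\tau\le\rho$ and \eqref{H}, we get for $|x|\le2R$
\begin{align*}
\frac{\chi(x+\beta)-\chi(x)}\beta&=D\chi(x)+O(\tau v^{-3}),&H(x)&=xB+O(\tau+v\theta(v))=O(v),\\
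\frac{H(x)-H(x-\beta)}\beta&=B+O(\theta(2v)).
\end{align*}
Hence
\[K=D(x\chi)\,B+O\big(\theta(2v)v^{-1}+\tau v^{-2}\big)\quad\text{for }|x|\le2R,\]
and $K=0$ elsewhere. Here $D(x\chi)=\rho^{-1}D\kappa(x/\rho)-R^{-1}D\kappa(x/R)$. Put $N(t)=\frac1t\int_{-t}^t|W|^2$. From \eqref{pos} and \eqref{virial},
\[N(\rho/2)\le CN(R)+C\int_{-2R}^{2R}\Big(\frac{\theta(2v)}v+\frac\tau{v^2}\Big)|W|\,dx .\]
Split the integral into dyadic pieces and apply the Cauchy--Schwarz inequality to each. Since $\int_0^{16R}\theta(t)\,dt/t\le C\eta$, this yields
\begin{equation}\label{mono}
N(\rho/2)\le CN(R)+C\Big(\eta+\frac\tau\rho\Big)\sup_{\rho\le t\le4R}\sqrt{N(t)} .
\end{equation}

{\em Step 3: conclusion.} Let $S$ be the supremum of $N$ on $[\tau/\eta,4R]$; it is finite. By \eqref{top}, $N\le C\eta^2$ on $[R/2,4R]$. So \eqref{mono} gives $S\le C\eta^2+C\eta\sqrt S$, that is, $S\le C\eta^2$. Thus $M\le C\eta^2$ on $[\tau/\eta,\Delta]$. For $\tau\le t\le\tau/\eta$ we have $M(t)\le\eta^{-1}M(\tau/\eta)\le C\eta$. This proves \eqref{claim}. \qed

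\begin{prop}\label{unif}
If $\int_0^1\omega(t)\,dt/t<\infty$, then $\sup_x\dist(b_N(x),\cO)\to0$ as $N\to\infty$.
\end{prop}

\pf Let $q=q_n$ and $x_0\in\T$. We apply Lemma~\ref{key} to
\[\Phi(t)=\varphi^{(q)}(x_0+t/q),\qquad f(t)=\psi(x_0+t/q),\qquad\beta=q\beta_n .\]
Here $A(t)=b_q(x_0+t/q)$, and $X$ is a point of $\cO$ nearest to $b_q(x_0)$. By Lemma~\ref{den}, the quantities $|A(0)-X|$, $M(1)$ and $\vartheta(1)$ tend to $0$ uniformly in $x_0$. By \eqref{equi}, $\vartheta(t)\le C(\omega(t)+t)$. So $\int_0^1\vartheta(t)\,dt/t\to0$ uniformly as well, by dominated convergence.

Lemma~\ref{key} now shows that the mean of $|b_q-\psi|$ over intervals of length $2\sqrt{|\beta_n|/q}$ tends to $0$ uniformly. Covering longer intervals by these, we find $\ep_n\to0$ such that
\begin{equation}\label{short}
\int_I|b_{q_n}-\psi|\le\ep_n|I|\qquad\text{whenever }|I|\ge2\sqrt{|\beta_n|/q_n}.
\end{equation}

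Put
\[\Sigma(N)=\sup_x\int_x^{x+1/N}|a_N-N\psi| .\]
We claim that $\Sigma(N)\to0$. First let $N=Jq\le q_{n+1}$ with $J$ a positive integer. Then
\[|a_N-N\psi|(u)\le q\sum_{j<J}|b_q-\psi|(u+j\beta_n).\]
The intervals $[x,x+1/N]+j\beta_n$, $0\le j<J$, lie in an interval of length $1/N+J|\beta_n|\ge2\sqrt{|\beta_n|/q}$. As $N|\beta_n|\le1$, they cover each point at most $\min(J,2/(N|\beta_n|))$ times. Hence \eqref{short} gives
\[\Sigma(Jq)\le q\,\ep_n\Big(\frac JN+\frac{2J}N\Big)=3\ep_n .\]

Now let $q_n\le N<q_{n+1}$ and fix $k$. Successive division with remainder gives $N=\sum_{l=0}^kJ_lq_{n-l}+N'$, where $J_lq_{n-l}<q_{n-l+1}$ and $N'<q_{n-k}\le2^{1-k/2}N$. Using the identity
\[a_{N_1+N_2}-(N_1+N_2)\psi=(a_{N_1}-N_1\psi)+U^{N_1}(a_{N_2}-N_2\psi),\]
we get $\Sigma(N)\le3\sum_{l\le k}\ep_{n-l}+C2^{-k/2}$. The claim follows.

Finally, take $N$ large and $\Sigma(N)<\ep^2<1$. Every interval $[x,x+\ep/N]$ contains a point $u$ with $\psi(u)\in\cO$ and $|b_N(u)-\psi(u)|\le\ep$. By \eqref{equi}, $\dist(b_N(x),\cO)\le C\ep+C\omega(1/N)$. \qed

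\section{Regularity of the invariant section}\label{sreg}

Throughout this section $\int_0^1\omega(t)\,dt/t<\infty$. We use asymptotically holomorphic extensions in the sense of Dyn'kin \cite{Dy}. They were applied to monotonic $SL(2,\R)$--cocycles by Avila and Krikorian \cite{AK}, whose idea we borrow. For analytic cocycles, the hyperbolicity created by complexifying $x$ is studied in \cite{AJS}, and it is related to the degree in \cite{HPZ}.

Fix $\kappa\in C_c^\infty(\R)$ equal to $1$ near $0$. For $z=x+iy$ with $y>0$, put
\[\varphi(z)=\sum_k\hat\varphi(k)\,\kappa(ky)\,e^{2\pi ikz},\qquad w(y)=\sup_x|\dbar\varphi(x+iy)|,\]
where $\dbar=\frac12(\partial_x+i\partial_y)$. The function $\dbar\varphi(\cdot+iy)$ is obtained from $D\varphi$ by the Fourier multiplier $\frac1{4\pi}D\kappa(ky)e^{-2\pi ky}$. As a function of $ky$ this is smooth, with compact support not containing $0$. Hence
\begin{equation}\label{w}
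w(y)\le C\omega(y),\qquad\text{and}\quad w(y)\le Cy^{s-1}\ \text{ if }\varphi\in\cC^s .
\end{equation}
Also $\partial_x\varphi(x+iy)\to D\varphi(x)$ uniformly as $y\to0$, and $\partial_y\varphi=i\partial_x\varphi-2i\dbar\varphi$. Therefore
\begin{equation}\label{taylor}
\varphi(x+iy)=\big(I-y\,a(x)+o(y)\big)\varphi(x).
\end{equation}
If $\varphi$ is analytic we use its holomorphic extension instead. It satisfies \eqref{taylor}, with $w=0$.

From now on $n=\lfloor1/y\rfloor$, and $o(1)$ refers to $y\to0$, uniformly in $x$.

\begin{lem}\label{prod}
We have $U^nb_n=b_n+o(1)$ and $\varphi^{(n)}(x+iy)=\big(e^{-b_n(x)}+o(1)\big)\varphi^{(n)}(x)$.
\end{lem}

\pf By Proposition~\ref{unif}, $|b_N|\to d(\varphi)$ uniformly. Since $b_{2n}=\frac12(b_n+U^nb_n)$, the parallelogram law gives the first claim.

Fix $k$ and cut $[0,n)$ into $k$ consecutive blocks of lengths $n_l=n/k+O(1)$. Let $c_l$ be the average of $U^ja(x)$ over the $l$th block. Then $|c_l|=d(\varphi)+o(1)$ and $b_n=\sum(n_l/n)c_l$. So
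\[\sum_l\frac{n_l}n|c_l-b_n|^2=\sum_l\frac{n_l}n|c_l|^2-|b_n|^2=o(1).\]
By \eqref{taylor},
\[\varphi^{(n)}(x+iy)\,\varphi^{(n)}(x)^{-1}=\prod_{j=0}^{n-1}\big(I-yU^ja(x)+o(y)\big).\]
The product over each block is $I-b_n/k+O(k^{-2})+o(1)$. So the whole product is $e^{-b_n}+O(1/k)+o(1)$, and $k$ is arbitrary. \qed

\begin{lem}\label{ext}
There are $y_0>0$ and a bounded, $1$--periodic, matrix-valued $C^1$ function $\Psi$ on the strip $0<y\le y_0$ such that
\[\Psi(x+iy)=b_n(x)+o(1),\qquad|\dbar\Psi(x+iy)|\le Cw(y)/y .\]
\end{lem}

\pf Following Mather \cite{Ma}, we detect the invariant splitting through the spectrum of a weighted shift. On $\ell^2(\Z,\C^m)$ let
\[(S_zu)_j=\varphi(z+j\alpha)\,u_{j+1}.\]
For $y>0$ the map $z\mapsto S_z$ is $C^1$ in operator norm, and $\|S_z\|\le1+Cy$. Thus $\|\dbar(S_z^n)\|\le Cn\,w(y)$. Let $V=S_x^n$, which is unitary. Let $B$ be the self-adjoint operator of multiplication by the sequence $b_n(x+j\alpha)$. Lemma~\ref{prod} says that
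\[S_z^n=e^{-B}V+o(1),\qquad[V,B]=o(1).\]

Let $\Lambda$ be the set of eigenvalues of the matrices in $\cO$. Fix a real $\mu\notin\Lambda$ and put $3c=\dist(\mu,\Lambda)$. By Proposition~\ref{unif}, for small $y$ the spectrum of $B$ misses $(\mu-2c,\mu+2c)$. So $Q=\mathbf 1_{(\mu,\infty)}(B)$ is a fixed continuous function of $B$, and $[V,Q]=o(1)$. It follows that
\[S_z^n=S_+\oplus S_-+o(1)\]
with respect to the ranges of $Q$ and $I-Q$, where $\|S_+\|\le e^{-\mu-2c}$ and $\|S_-^{-1}\|\le e^{\mu-2c}+o(1)$. Hence the resolvent of $S_z^n$ is uniformly bounded on the annulus $e^{-\mu-c}\le|\zeta|\le e^{-\mu+c}$.

As $ny\to1$, the operator $S_z$ has no spectrum on the circle $|\zeta|=e^{-\mu y}$. Its Riesz projection for the inside of that circle is
\[P_\mu(z)=\frac1{2\pi i}\oint_{|\zeta|=e^{-\mu}}(\zeta-S_z^n)^{-1}\,d\zeta=Q+o(1).\]
The definition of $P_\mu(z)$ does not involve $n$, and the integral formula stays valid near $z$ with the same $n$. So $P_\mu$ is of class $C^1$. Differentiating the formula gives $\|\dbar P_\mu\|\le Cw(y)/y$.

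Let $\Pi_\mu(z)$ be the $(0,0)$ block of $P_\mu(z)$, so that $\Pi_\mu(z)=\mathbf 1_{(\mu,\infty)}(b_n(x))+o(1)$. Write $\Lambda=\{\lambda_0<\dots<\lambda_k\}$ and choose $\mu_l\in(\lambda_{l-1},\lambda_l)$. The function
\[\Psi=\lambda_0I+\sum_{l=1}^k(\lambda_l-\lambda_{l-1})\Pi_{\mu_l}\]
has the required properties. \qed

\noindent{\bf Proof of the assertions on $\psi$ in Theorem~\ref{main}. }
By Lemma~\ref{ext}, $\Psi(\cdot+iy)\to\psi$ in $L^2$. Let $c_k(y)$ and $g_k(y)$ be the Fourier coefficients of $\Psi(\cdot+iy)$ and $\dbar\Psi(\cdot+iy)$. Then $\frac d{dy}(e^{2\pi ky}c_k)=-2ie^{2\pi ky}g_k$, and so
\begin{equation}\label{four}
\hat\psi(k)=e^{2\pi ky_0}c_k(y_0)+2i\int_0^{y_0}e^{2\pi ky}g_k(y)\,dy .
\end{equation}
We use this for $k<0$. That is enough, because $\psi$ is Hermitian and hence $\hat\psi(-k)=\hat\psi(k)^*$.

Let $\psi_j$ be the smooth Littlewood--Paley block of $\psi$ with frequencies $k\asymp-2^j$. Multiplying its symbol by $e^{2\pi ky}$ gives a kernel with $L^1$--norm at most $C_L(1+2^jy)^{-L}$, for any $L$. So \eqref{four} yields
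\[\sup|\psi_j|\le C_L2^{-jL}+C_L\int_0^{y_0}(1+2^jy)^{-L}\,w(y)\,\frac{dy}y .\]
We now use \eqref{w}.
\begin{itemize}
\item If $\varphi\in\cC^s$, take $L>s-1$. The right side is $O(2^{-j(s-1)})$, so $\psi\in\cC^{s-1}$. This also covers $C^\infty$.
\item Under \eqref{logdini} the right side is summable in $j$, since $\sum_j(1+2^jy)^{-1}\le C\log(2/y)$. So $\psi$ is continuous.
\item If $\varphi$ is analytic, then $g_k=0$ and $|\hat\psi(k)|\le Ce^{-2\pi|k|y_0}$. So $\psi$ is analytic.
\end{itemize}
In all cases $|b_N-\psi|$ is continuous. By \eqref{block} and the unique ergodicity of $T$,
\[\limsup_{n\to\infty}\,\sup_x|b_n-\psi|\le\int|b_N-\psi|\,d\lambda\]
for every $N$. Hence $b_n\to\psi$ uniformly. \qed

\section{Transfer functions}

\noindent{\bf End of the proof of Theorem~\ref{main}. }
The group $Z$ is the centralizer of a torus, so it is connected. The map $g\mapsto g^{-1}\psi_0g$ is an analytic principal $Z$--bundle $G\to\cO_G$.

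Approximate $\psi$ uniformly by an analytic loop in $\cO_G$. A horizontal lift $\tilde p:\R\to G$ of that loop, for the invariant connection, satisfies $\tilde p(x+1)=e^\zeta\tilde p(x)$ for some $\zeta$ in the Lie algebra $\mathfrak z$ of $Z$. Replacing $\tilde p$ by $e^{-x\zeta}\tilde p$, we obtain an analytic periodic lift. Now $\tilde p\psi\tilde p^{-1}$ stays close to $\psi_0$. If $\mathfrak s$ is an analytic local section of the bundle near $\psi_0$, then $p=\mathfrak s(\tilde p\psi\tilde p^{-1})\,\tilde p$ is as regular as $\psi$ and satisfies $p\psi p^{-1}=\psi_0$. The equation $U\psi=\psi$ says that $\delta$ commutes with $\psi_0$. This proves (ii), together with its smooth, analytic and continuous versions.

Let $s>2$. Let $\pi$ be the orthogonal projection of the Lie algebra of $G$ onto $\mathfrak z$; it commutes with conjugation by $Z$. Put $\xi=\pi(Dp\,p^{-1})\in\cC^{s-2}$. The solution $u:\R\to Z$ of $Du=-u\xi$, $u(0)=I$, is of class $\cC^{s-1}$. It satisfies $u(x+1)=e^{\zeta}u(x)$ for some $\zeta\in\mathfrak z$. Replacing $p$ by $e^{-x\zeta}up$ makes $\xi$ equal to the constant $-\zeta$. Differentiating $\delta$ and applying $\pi$, we get
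\[D\delta\,\delta^{-1}=-\zeta+\pi(i\,pap^{-1})+\delta\zeta\delta^{-1}\in\cC^{s-1}.\]
This proves (iii). \qed

\noindent{\bf Proof of Corollary~\ref{su2}. }
Put $d=d(\varphi)$ and take $\psi_0=d\sigma$. Then $Z$ is the diagonal subgroup, so $\delta=\diag(\gamma,\bar\gamma)$.

Choose a smooth $\tilde p:\T\to SU(2)$ within $\ep$ of $p$, and put $F_n=\tilde p\,\varphi^{(n)}(\tilde p\circ T^n)^{-1}$. Then $F_n=\delta^{(n)}+O(\ep)$ for all $n$. For large $n$, the uniform convergence of $b_n$ gives $DF_n=in(d\sigma+O(\ep))F_n$. So the winding number of the upper left entry of $F_n$ equals both $n\deg\gamma$ and $n(d/2\pi+O(\ep))$. Hence $d=2\pi\deg\gamma$.

Let $f$ be continuous, Hermitian and traceless, with $Uf=f$. The diagonal entries of $pfp^{-1}$ are $T$--invariant, hence constant. Its upper right entry $u$ satisfies $u=\gamma^2\,u\circ T$. So $|u|$ is constant, and comparing winding numbers forces $u=0$. Thus $f$ is a constant multiple of $\psi$. If $p_1$ is any continuous transfer function to a diagonal cocycle, this applies to $f=p_1^{-1}\sigma p_1$. \qed

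We can now say exactly when the normal form of \cite{Kr,Fr2} holds.

\begin{cor}
All $C^\infty$--cocycles $\T\to SU(2)$ with nonzero degree are $C^\infty$--cohomologous to cocycles of the form \eqref{normal} if and only if $\alpha$ is Diophantine.
\end{cor}

\pf By Corollary~\ref{su2} we may assume that $\varphi=\diag(\gamma,\bar\gamma)$, where $\gamma=e^{2\pi i(rx+u(x))}$, $r\ge1$, and $u$ is real, smooth and of mean $w$. If $\alpha$ is Diophantine, then $u-w=v\circ T-v$ with $v$ smooth, and this gives \eqref{normal}.

If $\alpha$ is Liouville, there is a smooth $u$ for which this equation has no continuous solution. By Corollary~\ref{su2}, a continuous transfer function from $\varphi$ to \eqref{normal} is diagonal, possibly after multiplication by a constant antidiagonal matrix. A continuous branch of its argument, with the linear part removed, would be such a solution. \qed

\section{Examples}

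The examples are built by successive conjugations, in the manner of Anosov and Katok \cite{AnK}. Fix $\alpha$ and $r$, and put $E(x)=\diag(e^{2\pi irx},e^{-2\pi irx})$. For smooth $p:\T\to SU(2)$ set
\[\varphi_p=p^{-1}E\,(p\circ T),\qquad\psi_p=2\pi r\,p^{-1}\sigma p .\]
For the cocycle $\varphi_p$ we have $b_n=\psi_p+O(1/n)$ uniformly. The values of $\psi_p$ lie on the sphere $\cO$ of traceless Hermitian matrices of norm $2\pi r$. Below, $V$ denotes an element of $\mathfrak{su}(2)$ with zero diagonal and $|V|=1$.

\begin{lem}\label{step}
For every integer $k\ge1$ there is a constant $C=C(k,r)$ with the following property. Let $p$ and $V$ be given, and let $O\subset\T$ be open with $\lambda(O)>1/2$. For all large $n$, with $q=q_n$ and $h=1/(4kq)$, there is a smooth $Y:\T\to\mathfrak{su}(2)$ such that
\[|Y|\le1,\qquad Y(0)=V,\qquad Y(h)=Y(2h)=\dots=Y(kh)=0 .\]
Moreover, for $0<t\le1$ and $\tilde p=e^{tY}p$, the function $\varphi_{\tilde p}-\varphi_p$ is supported in $O$ and
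\[|D^j(\varphi_{\tilde p}-\varphi_p)|\le Ctq^{j-1},\qquad0\le j\le k .\]
\end{lem}

\pf Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi(0)=1$. Put $Y_0(x)=\chi(x/h)V$, regarded as a function on $\T$. Let $Lf=E(f\circ T)E^{-1}$ and $J=\lfloor(q-1)/2\rfloor$. For $|l|\le J$ the function $L^lY_0$ is supported within distance $h$ of $-l\alpha$, and $|D^jL^lY_0|\le Cq^j$. These supports are disjoint, and none of them meets $[h,kh]$.

Call $l$ {\em good} if the support of $L^lY_0$ lies in $O$. By equidistribution, for large $n$ each of the ranges $-J<l\le0$ and $0<l\le J$ contains at least $q/5$ good indices. So we can choose numbers $c_l\in[0,1]$ with $c_0=1$ and $c_{\pm J}=0$, such that $|c_l-c_{l-1}|\le5/q$ for good $l$ and $c_l=c_{l-1}$ for the other $l$. Put
\[Y=\sum_{|l|<J}c_lL^lY_0,\qquad F=Y-LY=\sum_{-J<l\le J}(c_l-c_{l-1})L^lY_0 .\]
Then $F$ is supported in $O$, $|D^jY|\le Cq^j$ and $|D^jF|\le Cq^{j-1}$. Finally,
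\[\varphi_{\tilde p}-\varphi_p=p^{-1}\big(e^{-tY}e^{t(Y-F)}-I\big)E\,(p\circ T),\]
where
\[e^{-tY}e^{t(Y-F)}-I=-t\int_0^1e^{-utY}Fe^{ut(Y-F)}\,du .\]
The estimates follow from the Leibniz rule, once $q$ is so large that $|D^jp|\le q^j$ for $j\le k$. \qed

One such step moves $\psi_p(0)$ by about $t$, and it costs about $t$ in the $C^1$--norm. The point of the next lemma is that the moves can be made to add up, while the costs are nearly orthogonal.

\begin{lem}\label{move}
For every smooth $p$, every $X\in\cO$ and every $\ep>0$ there is a smooth $\tilde p$ with $\psi_{\tilde p}(0)=X$ and $\|\varphi_{\tilde p}-\varphi_p\|_{C^1}\le3\ep$.
\end{lem}

\pf We may assume $X\ne\psi_p(0)$. Choose $V$ and $0<\tau\le\pi/2$ with $X=2\pi r\,p(0)^{-1}e^{-\tau V}\sigma e^{\tau V}p(0)$. Let $C=C(1,r)$ and $t=\tau/N$, where $N$ is so large that $t\le1$, $Ct\le\ep$ and $2NC^2t^2<\ep^2/2$.

Starting from $p_0=p$, we construct $p_1,\dots,p_N$ such that $u_l=D(\varphi_{p_l}-\varphi_p)$ satisfies
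\[\sup|u_l|\le2\ep,\qquad\int|u_l|^2\le2lC^2t^2 .\]
Given $p_l$ with $l<N$, the open set $O=\{|u_l|<\ep\}$ has measure greater than $1/2$. Apply Lemma~\ref{step} with $k=1$ and this $O$ to obtain $p_{l+1}$. The function $u_{l+1}-u_l$ is supported in $O$ and bounded by $Ct$, so $\sup|u_{l+1}|\le2\ep$. Integration by parts gives
\[\int\langle u_l,u_{l+1}-u_l\rangle=-\int\langle Du_l,\varphi_{p_{l+1}}-\varphi_{p_l}\rangle=O(1/q).\]
So the $L^2$ bound holds for $l+1$ if $q$ is large. For large $q$ we also have $|\varphi_{p_{l+1}}-\varphi_{p_l}|\le\ep/N$. Since $p_N(0)=e^{\tau V}p(0)$, we can take $\tilde p=p_N$. \qed

\noindent{\bf Proof of Theorem~\ref{sharp}. }
Both examples are $C^1$--limits $\varphi=\lim\varphi_{p_l}$ with $p_0=I$. Having chosen $p_l$, $l\ge1$, we choose $n_l>l$ such that $\sup|b_{n_l}-\psi_{p_l}|<1/l$ for the cocycle $\varphi_{p_l}$. We make all later perturbations so small in $C^1$ that
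\begin{equation}\label{keep}
\sup|b_{n_l}-\psi_{p_l}|<1/l\quad\text{for the limit cocycle }\varphi\text{ as well}.
\end{equation}
In particular $d(\varphi)=2\pi r$.

(i) By Lemma~\ref{move} we can arrange that the sequence $\psi_{p_l}(0)$ is dense in $\cO$. By \eqref{keep}, every $X\in\cO$ is then a limit point of $b_n(0)$.

The maps $(x,g)\mapsto(x,hg)$, $h\in SU(2)$, commute with $T_\varphi$. The images of one minimal set under these maps are minimal and cover $\T\times SU(2)$. So the orbit closure $\mathcal M$ of $(0,I)$ is minimal. Its fibres over $\T$ are cosets $Hg$ of the closed subgroup $H=\{h:h\mathcal M=\mathcal M\}$.

Fix $X\in\cO$. The Birkhoff averages of $(x,g)\mapsto g\,a(x)g^{-1}$ along the orbit of $(0,I)$ are the matrices $b_n(0)$. So there is a $T_\varphi$--invariant probability measure $\nu$ on $\mathcal M$ with $\int g\,a(x)g^{-1}d\nu=X$. It projects to $\lambda$, and invariance gives
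\[X=\lim_{n\to\infty}\int g\,b_n(x)g^{-1}\,d\nu=\int g\,\psi(x)g^{-1}\,d\nu .\]
Since $|\psi|=|X|$, strict convexity forces $g\psi(x)g^{-1}=X$ for $\nu$--almost every $(x,g)$. Thus for almost every $x$ the fibre of $\mathcal M$ over $x$ contains a $g$ with $g\psi(x)g^{-1}=X$.

Let $X$ run through a countable dense set, and choose one $x$ that works for all of them. We see that $H$ has a dense orbit in the sphere $\cO$. So $H$ acts transitively on $\cO$, and $\dim H\ge2$. This forces $H=SU(2)$, and $T_\varphi$ is minimal. A continuous transfer function $p$ to a diagonal cocycle would give the nonconstant continuous invariant function $g\,p(x)^{-1}\sigma p(x)g^{-1}$, which is impossible.

(ii) Fix an integer $k>s$. Obtain $p_l$ from $p_{l-1}$ by Lemma~\ref{step}, with $O=\T$, a very large denominator $q$, and $t=t_l=q^{1-s}/\log q$. Write $h_l=1/(4kq)$. By interpolation,
\[\|\varphi_{p_l}-\varphi_{p_{l-1}}\|_{C^s}\le C/\log q .\]
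So the limit $\varphi$ is of class $C^s$ if the denominators grow fast enough. Also $|\psi_{p_l}-\psi_{p_{l-1}}|\le Ct_l$. By \eqref{keep}, the uniform limit of $\psi_{p_l}$ is the section $\psi$ of $\varphi$.

Consider $k$th differences at $0$ with step $h_l$. The function $\psi_{p_l}-\psi_{p_{l-1}}$ vanishes at $h_l,\dots,kh_l$ and has norm at least $t_l$ at $0$. So its $k$th difference has norm at least $t_l$. The $k$th difference of the smooth function $\psi_{p_{l-1}}$ is $O(q^{-k})$, which is less than $t_l/4$ for large $q$. The later steps can be chosen to contribute less than $t_l/4$ in total. Hence the $k$th difference of $\psi$ is at least $t_l/2$.

For $s'>s-1$ we have $t_l/h_l^{s'}\to\infty$. So $\psi\notin\cC^{s'}$ for $s-1<s'<k$, and therefore for all $s'>s-1$. By Corollary~\ref{su2}, no transfer function from $\varphi$ to a diagonal cocycle lies in $\cC^{s'}$. \qed

\end{document}
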